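\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\cost}{\operatorname{cost}}
\newcommand{\on}{\curvearrowright}
\newcommand{\G}{\mathcal{G}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bone}{\beta_1^{(2)}}

\theoremstyle{plain}
\newtheorem{mytheorem}{Theorem}
\renewcommand{\themytheorem}{\Alph{mytheorem}}
\newtheorem{mycor}[mytheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{repA}{Theorem A}
\newtheorem*{repB}{Theorem B}
\newtheorem*{repC}{Theorem C}
\newtheorem*{repE}{Corollary E}

\title[The Cost of Groups Satisfying an Identity]{The Cost of Groups Satisfying a Law or a Mixed Identity}
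\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using the Gaussian deformation attached to an unbounded 1-cocycle, we compute the cost of countable groups that satisfy an identity. We prove that every infinite group satisfying a nontrivial law has cost 1, and hence vanishing first $\ell^2$-Betti number. This covers all infinite groups of bounded exponent and answers a question of Donoso-Echenique and Silva. More generally, a group of cost greater than 1 has no nontrivial mixed identity once a finite normal subgroup is factored out. The proof uses the failure of the deformation to converge uniformly to place the group with infinite index in a limit group, where a sparse family of its cosets can be connected cheaply. We also obtain fixed price 1 for finitely generated groups which satisfy a law and have large abelian subgroups, and we draw a consequence for measure equivalence.
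\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and statement of results.}
A basic problem in measured group theory is to decide which infinite groups have cost 1. The \emph{cost} of a free probability measure preserving (pmp) action, introduced by Levitt \cite{Le95} and developed by Gaboriau \cite{Ga00}, is the infimum of the average number of edges per point needed to connect the orbits. The cost of a countable group $\Gamma$ is the infimum of the costs of its free pmp actions, and $\Gamma$ has \emph{fixed price} 1 if all of these actions have cost 1. For infinite $\Gamma$, Gaboriau proved in \cite{Ga02} that
\begin{equation}\label{E: betti}
1+\bone(\Gamma)\le \cost(\Gamma),
\end{equation}
where $\bone$ is the first $\ell^2$-Betti number, and he asked whether equality always holds.

Infinite amenable groups have fixed price 1 by \cite{OW80}, and Gaboriau extended this to groups with an infinite amenable normal subgroup. Fixed price 1 was later established for inner amenable groups by Tucker-Drob \cite{TD20}, for higher rank lattices by Fr\k{a}czyk, Mellick and Wilkens \cite{FMW23}, and for products of infinite groups by Khezeli \cite{Kh25}; see also \cite{Sl26}. Hutchcroft and Pete showed in \cite{HP20} that infinite groups with property (T) have cost 1. It is now known that cost 1 does not imply fixed price 1 \cite{OAI26}.

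A group \emph{satisfies a law} if some nontrivial element of a free group $\FF_r$ evaluates to the identity on all of its $r$-tuples. Such a group need not be amenable \cite{Ad82}, may have no infinite abelian subgroup, and can fail to have property (T) even when it is a free Burnside group \cite{Os18}. Feldkamp and Kionke \cite{FK23} bounded the first $\ell^2$-Betti number of groups of prime exponent, and showed that it vanishes for free Burnside groups of large prime exponent. Donoso-Echenique and Silva \cite{DS26} then proved that free Burnside groups of large odd exponent have cost 1. They asked in \cite[Question 1.6]{DS26} whether any group of bounded exponent has cost greater than 1. We show that none does, and that the form of the law is irrelevant:

\begin{mytheorem}\label{T: law}
Every countably infinite group which satisfies a law has cost $1$ and vanishing first $\ell^2$-Betti number. In particular, this holds for every countably infinite group of bounded exponent.
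\end{mytheorem}

The hypothesis cannot be weakened to torsion, since Osin constructed torsion groups with $\bone>0$ in \cite{Os09}. The identity may, however, contain constants. A \emph{mixed identity} of $\Gamma$ is a nontrivial element of $\Gamma*\FF_r$ which evaluates to the identity under every substitution of elements of $\Gamma$ for the generators of $\FF_r$. Hull and Osin proved that an acylindrically hyperbolic group with no nontrivial finite normal subgroup has no mixed identity \cite{HO16}. The same conclusion can be drawn from cost alone. Recall that the \emph{FC-center} of a group consists of the elements with finite conjugacy class.

\begin{mytheorem}\label{T: mixed}
Let $\Gamma$ be a countable group with $\cost(\Gamma)>1$, for instance one with $\bone(\Gamma)>0$. Then the FC-center $W$ of $\Gamma$ is finite, and $\Gamma/W$ has no mixed identity.
\end{mytheorem}

One has to factor out $W$, as the example $\FF_2\times\ZZ/2\ZZ$ shows. Theorem \ref{T: mixed} says that equality holds in \eqref{E: betti} for every icc group with a mixed identity.

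The actions which witness Theorem \ref{T: law} are not Bernoulli in general. When there are large abelian subgroups they can be replaced by Bernoulli actions, and we obtain more:

\begin{mytheorem}\label{T: price}
Let $\Gamma$ be a finitely generated group which satisfies a law and has abelian subgroups of arbitrarily large or infinite order. Then $\Gamma$ has fixed price $1$.
\end{mytheorem}

\begin{mycor}\label{C: price}
Let $\Gamma$ be an infinite finitely generated group which satisfies a law.

(1). If $\Gamma$ has unbounded exponent, or is a $2$-group, or is residually finite, then $\Gamma$ has fixed price $1$.

(2). If $\Gamma_1\ge\Gamma_2\ge\cdots$ are normal subgroups of finite index with trivial intersection, then $\operatorname{rank}(\Gamma_k)/[\Gamma:\Gamma_k]\to0$.
\end{mycor}

We do not decide whether groups of bounded exponent whose abelian subgroups have bounded order, such as the free Burnside groups of large odd exponent, have fixed price 1.

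Our last statement concerns measure equivalence.

\begin{mycor}\label{C: ME}
Let $\Gamma$ be a countable group which is measure equivalent to a free product of two infinite groups, or which is nonamenable and has a free pmp action with treeable orbit equivalence relation. Then $\Gamma$ satisfies no law, and its quotient by the FC-center has no mixed identity.
\end{mycor}

\subsection{Organization and strategy}
By \cite{HP20}, the main case is a finitely generated group $\Gamma$ without property (T), that is, with an unbounded 1-cocycle. In \cite{Ho16}, building on \cite{PS12, Si11}, Hoff associates to such a cocycle a Gaussian extension of the orbit equivalence relation and a deformation which converges to the identity pointwise but not uniformly. He plays the lack of uniformity against a tensor product decomposition. We play it against an identity.

Far out in $\Gamma$, the deformation separates elements while barely moving the generators. In the limit this gives a group $\Lambda\supset\Gamma$ with the same identities, together with a random union of $\Gamma$-cosets of density $p$. These cosets can be spanned at cost $O(p)$. After a few random edges are added, the identity forces any two points of $\Lambda$ to be connected with probability bounded below. This gives cost 1 for $\Lambda$, and the estimate passes back to $\Gamma$.

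Section \ref{S: prelim} collects the preliminaries. Section \ref{S: deduce} isolates the percolation argument as a general criterion for cost 1, Theorem \ref{T: deduce}. Section \ref{S: deform} constructs the limit and transfers cost from it, and Section \ref{S: main} combines the two to prove Theorems \ref{T: law} and \ref{T: mixed}. Theorem \ref{T: price} and Corollary \ref{C: price} are proved in Section \ref{S: price}, and Corollary \ref{C: ME} in Section \ref{S: ME}.

Several ingredients have earlier sources. Bounding cost by a sparse connected set, and keeping or discarding whole clusters independently, are ideas from \cite{HP20}. Adding a few independent edges is the sprinkling technique of percolation theory. Lemma \ref{L: twopoint} is a version of an argument of Ioana, Kechris and Tsankov \cite{IKT09}; compare \cite{LS99}. The finiteness property in Lemma \ref{L: fine} is Bowditch's fineness \cite{Bo12}. Proposition \ref{P: transfer} adapts Kechris's proof that cost is monotone under weak containment \cite{Ke10}, and parallels Pichot's semicontinuity theorem for $\bone$ \cite{Pi06}.

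\section{Preliminaries}\label{S: prelim}

Throughout, groups are countable and probability spaces are standard.

\subsection{Graphings and Cost}
Let $\Lambda\on(X,\mu)$ be a free pmp action. A \emph{graphing} is a family $\G=(E_\lambda)_{\lambda\in\Lambda}$ of measurable subsets of $X$, and its cost is $C(\G)=\sum_\lambda\mu(E_\lambda)$. For $x\in X$, let $\G(x)$ be the graph on $\Lambda$ with an edge from $g$ to $g\lambda$ whenever $g^{-1}x\in E_\lambda$. Then $\G(hx)=h\G(x)$ for $h\in\Lambda$. We set
\[
\cost(\Lambda\on X)=\inf\{C(\G): \G(x)\text{ is connected for a.e. }x\}.
\]
Identifying $g$ with $g^{-1}x$ shows that this is the usual cost of the orbit equivalence relation. It is at least 1 when $\Lambda$ is infinite. Graphings can be pulled back, so a free action costs no more than any free factor of it. We use the following results.

\begin{itemize}
\item[(C1)] The orbit equivalence relation of a pmp action of an amenable group has cost at most the total measure of the space \cite{OW80, Le95}. A group with an infinite amenable normal subgroup has fixed price 1 \cite[VI.24]{Ga00}.
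\item[(C2)] If $Y\subset X$ meets a.e. class of a pmp equivalence relation $\R$, then $\cost(\R)=\cost(\R|_Y)+1-\mu(Y)$, where the measure on $Y$ is not normalized \cite[II.6]{Ga00}.
\item[(C3)] An infinite group with property (T) has cost 1 \cite{HP20}.
\item[(C4)] Among the free pmp actions of an infinite finitely generated group, the Bernoulli actions have maximal cost \cite{AW13}.
\end{itemize}

The next lemma is standard.

\begin{lemma}\label{L: union}
An increasing union $\Gamma=\bigcup_{k\ge1}\Gamma_k$ of infinite groups of cost $1$ has cost $1$.
\end{lemma}
\begin{proof}
For $k,m\ge1$, co-induce to $\Gamma$ a free action of $\Gamma_k$ of cost less than $1+1/m$. Take the product of all these actions with a Bernoulli action. In the product, the orbit equivalence relation $\R_k$ of each $\Gamma_k$ has cost 1. Given $\epsilon>0$, choose $Y_k$ meeting a.e. $\R_k$-class with $\mu(Y_k)<2^{-k}\epsilon$. By (C2), the relation $\R_{k+1}|_{Y_k}$ has cost $\mu(Y_k)$, and together with $\R_k$ it generates $\R_{k+1}$. Hence $\bigcup_k\R_k$ has cost at most $1+\epsilon$.
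\end{proof}

\subsection{Gaussian Extensions}
Let $\Lambda$ be infinite, and let $\varphi:\Lambda\to\RR$ be positive definite with $\varphi(1)=1$. Write $X_\varphi$ for the space $(\RR\times[0,1])^\Lambda$ of configurations $x=(\xi_g,\omega_g)_{g\in\Lambda}$ with the following measure. The field $\xi$ is centered Gaussian with $\mathbb{E}[\xi_g\xi_h]=\varphi(g^{-1}h)$, and the $\omega_g$ are uniform, independent of each other and of $\xi$. The shift $(hx)_g=x_{h^{-1}g}$ is a free pmp action. Its orbit equivalence relation is the Gaussian extension, in the sense of \cite[Section 4.1]{Ho16}, of the Bernoulli relation by the cyclic representation of $\varphi$.

For a subgroup $\Lambda_0\le\Lambda$, we write $X_{\Lambda_0}$ for $X_\varphi$ with $\varphi=1_{\Lambda_0}$. Here $\xi$ is constant on each coset $g\Lambda_0$, and its values on different cosets are independent. If $[\Lambda:\Lambda_0]=\infty$, this is a generalized Bernoulli action over an index set with infinite orbits, and so it is ergodic.

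\subsection{Words with Constants}\label{SS: words}
A \emph{word of length $n\ge1$ over a group $H$} is an expression
\[
u=c_0z_{i_1}^{\epsilon_1}c_1z_{i_2}^{\epsilon_2}\cdots c_{n-1}z_{i_n}^{\epsilon_n}c_n
\]
in variables $z_1,\dots,z_r$, with $c_j\in H$ and $\epsilon_j=\pm1$. For $1\le j<n$, the constant $c_j$ is \emph{critical} if $i_j=i_{j+1}$ and $\epsilon_j=-\epsilon_{j+1}$. Each element of $H*\FF_r$ outside $H$ is given by a word whose critical constants are nontrivial. We call $u$ \emph{regular over $H$} if each critical constant has infinite conjugacy class in $H$. A law, written in reduced form, has no critical constants and so is regular over every group.

Let $H\le\Lambda$ be an infinite subgroup. We call $H$ \emph{$n$-recurrent in $\Lambda$} if for every $\lambda\in\Lambda$ and every finite $F\subset\Lambda$, there are signs $\epsilon_1,\dots,\epsilon_n$ and elements $d_1,\dots,d_{n-1}\in H\setminus F$ with
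\begin{equation}\label{E: recurrent}
\lambda^{\epsilon_1}d_1\lambda^{\epsilon_2}d_2\cdots d_{n-1}\lambda^{\epsilon_n}\in H.
\end{equation}
For example, $H$ is 2-recurrent if $H\cap\lambda H\lambda^{-1}$ is infinite for all $\lambda$. This is the $s$-normality condition used by Peterson and Thom \cite{PT11} to prove vanishing of $\bone$.

\begin{lemma}\label{L: words}
Let $H\le\Lambda$ be infinite, and let $u$ be a word of length $n$ which is regular over $H$. If $u(\Lambda^r)\subset H$, then $H$ is $n$-recurrent in $\Lambda$.
\end{lemma}
\begin{proof}
Fix $\lambda$ and $F$, and substitute $z_i=v_i\lambda w_i$ with $v_i,w_i\in H$. The value of $u$ is
\[
d_0\lambda^{\epsilon_1}d_1\cdots d_{n-1}\lambda^{\epsilon_n}d_n,\qquad d_j\in H,
\]
so \eqref{E: recurrent} holds. For $1\le j<n$ we have $d_j=y_jc_jy_j'$, where $y_j$ is $w_{i_j}$ or $v_{i_j}^{-1}$ according as $\epsilon_j$ is $1$ or $-1$, and $y_j'$ is $v_{i_{j+1}}$ or $w_{i_{j+1}}^{-1}$ according as $\epsilon_{j+1}$ is $1$ or $-1$.

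Choose the letters $v_1,w_1,\dots,v_r,w_r$ one at a time. If $c_j$ is not critical, then $d_j$ involves two different letters, and the requirement $d_j\notin F$ excludes finitely many values of the later one. If $c_j$ is critical, then $d_j$ is the conjugate of $c_j$ by a single letter or its inverse. The requirement then excludes finitely many cosets of the centralizer of $c_j$, which has infinite index in $H$. By B.~H.~Neumann's lemma \cite{Ne54}, a group is not a finite union of cosets of subgroups of infinite index. So each choice can be made.
\end{proof}

\subsection{Limits of a Group}
A \emph{limit} of $\Gamma$ is a countable group $\Lambda\ge\Gamma$ with maps $\rho_k:\Lambda\to\Gamma$, $k\ge1$, which are the identity on $\Gamma$ and have the following property. For all $g,h\in\Lambda$ and all large $k$,
\[
\rho_k(gh)=\rho_k(g)\rho_k(h),\qquad\text{and}\qquad\rho_k(g)\ne\rho_k(h)\ \text{ if }g\neq h.
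\]
This property survives passing to a subsequence of the maps $\rho_k$.

\begin{lemma}\label{L: limits}
(1). Let $(h^j_k)_k$, $j\ge1$, be sequences in $\Gamma$. After passing to a subsequence in $k$, there is a limit $\Lambda$ of $\Gamma$ with elements $h^j$ such that, for each $j$, we have $\rho_k(h^j)=h^j_k$ for all large $k$.

(2). If a word $u$ over $\Gamma$ has a finite set $V$ of values on $\Gamma$, then $u(\Lambda^r)\subset V$ for every limit $\Lambda$ of $\Gamma$.
\end{lemma}
\begin{proof}
For (1), consider the countable subgroup of $\Gamma^{\mathbb N}$ generated by the given sequences and the constant ones. By a diagonal argument, we may assume that each of its elements is either eventually trivial or eventually nontrivial. Let $\Lambda$ be the quotient by the eventually trivial elements. Choose a representative of each class, taking it constant when possible, and let $\rho_k$ be its $k$th coordinate.

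For (2), let $g=u(\lambda_1,\dots,\lambda_r)$. For large $k$ we have $\rho_k(g)=u(\rho_k(\lambda_1),\dots,\rho_k(\lambda_r))\in V$, and $\rho_k$ is injective on $V\cup\{g\}$. Since $\rho_k$ fixes $V$ pointwise, $g\in V$.
\end{proof}

\section{Deducing Cost One from a Recurrent Subgroup}\label{S: deduce}

We need two lemmas. The first says that it is enough to connect each pair of points with probability bounded below.

\begin{lemma}\label{L: twopoint}
Let $\Lambda\on(X,\mu)$ be free, ergodic and pmp, with $\Lambda$ infinite, and let $\G$ be a graphing. Suppose that for some $\delta>0$,
\[
\mu(\{x: 1\text{ and }\lambda\text{ are connected in }\G(x)\})\ge\delta\qquad\text{for all }\lambda\in\Lambda.
\]
Then $\cost(\Lambda\on X)\le1+C(\G)$.
\end{lemma}
\begin{proof}
Consider the Hilbert space of measurable functions $f(x,D)$, where $D$ runs over the components of $\G(x)$, with $\|f\|^2=\int\sum_D|f(x,D)|^2\,d\mu(x)<\infty$. The group acts unitarily by $(hf)(x,D)=f(h^{-1}x,h^{-1}D)$. Let $f_0(x,D)$ be the indicator of $1\in D$. By hypothesis, $\langle hf_0,f_0\rangle\ge\delta$ for all $h$. The element $f$ of least norm in the closed convex hull of $\Lambda f_0$ is therefore invariant, nonnegative and nonzero.

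By ergodicity, $f(x,\cdot)\ne0$ for a.e. $x$. Call a component \emph{marked} if $f(x,\cdot)$ attains its maximum there. The marked components depend equivariantly on $x$. Their number is finite and positive, so it is a.e. equal to a constant $m$.

Fix an enumeration of $\Lambda$, and a set $Z\subset X$ with $0<\mu(Z)<\epsilon/m$. Enlarge $\G=(E_\lambda)$ in two ways. Put each $x$ into $E_\lambda$ for the first $\lambda$ lying in a marked component of $\G(x)$. If $x\in Z$, also put $x$ into $E_\lambda$ for the first element $\lambda$ of each marked component. The added cost is at most $1+\epsilon$. In the new graph, every vertex is joined to a marked component, and every $g$ with $g^{-1}x\in Z$ is joined to all of them. Such a $g$ exists for a.e. $x$ by ergodicity. So the new graph is a.e. connected.
\end{proof}

In the second lemma, graphs may have loops, multiple edges and infinite degrees. A path is \emph{simple} if it repeats no vertex. A \emph{cycle} is a closed path of length at least 2 with no repeated edge and no repeated vertex other than its endpoints.

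\begin{lemma}\label{L: fine}
Suppose that in a graph $\Y$, for every $\ell$, no two distinct vertices are joined by infinitely many pairwise edge-disjoint simple paths of length at most $\ell$. Then for every $\ell$, each edge of $\Y$ lies on only finitely many cycles of length at most $\ell$.
\end{lemma}
\begin{proof}
It suffices to show that any two vertices are joined by only finitely many simple paths of length at most $\ell$. We use induction on $\ell$, the case $\ell=0$ being trivial. Suppose there were infinitely many such paths between two vertices, which are then distinct. If each edge lay on only finitely many of them, we could extract infinitely many edge-disjoint ones. So infinitely many of them cross one edge $e$ in the same direction. But by induction there are only finitely many possibilities for the part before $e$ and for the part after $e$.
\end{proof}

We now come to the criterion.

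\begin{theorem}\label{T: deduce}
Let $H\le\Lambda_0\le\Lambda$ be groups with $[\Lambda:\Lambda_0]=\infty$. Suppose that $H$ is infinite, is finitely generated or amenable, and is $n$-recurrent in $\Lambda$ for some $n$. Then $\cost(\Lambda\on X_{\Lambda_0})=1$.
\end{theorem}
\begin{proof}
Fix $p\in(0,1)$, and choose $s\in\RR$ with $\mu(\xi_1>s)=p$. The random set
\[
U=\{g\in\Lambda:\xi_g>s\}
\]
contains each coset $g\Lambda_0$ independently with probability $p$. In particular, it is a union of cosets $gH$. By a fixed isomorphism of measure spaces, we regard each $\omega_g$ as a family $(\omega_{g,\lambda})_{\lambda\in\Lambda}$ of independent uniform variables. Fix weights $a_\lambda>0$ with $\sum_\lambda a_\lambda=1$.

For $t\in(0,1)$, let $\sim_t$ be the smallest equivalence relation on $\Lambda$ such that
\[
g\sim_t gh\quad\text{if }g\in U,\ h\in H,\qquad\text{and}\qquad g\sim_t g\lambda\quad\text{if }\omega_{g,\lambda}\le ta_\lambda.
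\]
Its classes are the components of a graphing $\G_t$ with
\begin{equation}\label{E: cheap}
C(\G_t)\le Kp+t,
\end{equation}
where $K$ depends only on $H$. Indeed, the pairs of the second kind cost $t$. For the first kind, if $H$ has $K$ generators we use these on the $H$-invariant set $\{\xi_1>s\}$. If $H$ is amenable, we apply (C1) to this set and take $K=2$.

Put $\tau_t(\lambda)=\mu(1\sim_t\lambda)$. This is nondecreasing in $t$ for each of the countably many $\lambda$. We may therefore fix $t\in(0,p)$ at which all of these functions are continuous. Write $[g]$ for the $\sim_t$-class of $g$. We will prove that
\begin{equation}\label{E: lower}
\tau_t(\lambda)\ge p^n/n\qquad\text{for all }\lambda\in\Lambda.
\end{equation}
Fix $\lambda$. Let $\Y$ be the random graph whose vertices are the $\sim_t$-classes and which has, for each $g\in\Lambda$, one edge $e_g$ joining $[g]$ to $[g\lambda]$.

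\smallskip
{\it Claim:} Almost surely, each edge of $\Y$ lies on only finitely many cycles of length at most $n$.

\smallskip
{\it Proof of Claim:} Fix $g,h\in\Lambda$ and $\ell\ge1$. Let $Q$ be the event that $[g]\ne[h]$ and that these vertices are joined in $\Y$ by infinitely many edge-disjoint simple paths of length at most $\ell$. Let $t'\in(t,1)$. Condition on $\xi$ and on which of the inequalities $\omega_{g',\lambda'}\le ta_{\lambda'}$ hold. This determines $\Y$ and $Q$. Conditionally, the events $\{\omega_{g',\lambda}\le t'a_\lambda\}$, $g'\in\Lambda$, are independent, and each has probability at least $(t'-t)a_\lambda$.

So on $Q$, almost surely one of the edge-disjoint paths consists entirely of edges $e_{g'}$ with $\omega_{g',\lambda}\le t'a_\lambda$. Then $g\sim_{t'}h$, while $g\not\sim_th$. It follows that
\[
\mu(Q)\le\tau_{t'}(g^{-1}h)-\tau_t(g^{-1}h).
\]
Letting $t'$ decrease to $t$ gives $\mu(Q)=0$. The claim now follows from Lemma \ref{L: fine}.

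\smallskip
Let $N(g)$ be the set of $h\in\Lambda$ such that $e_g$ and $e_h$ lie on a common cycle of length at most $n$. By the claim, $N(g)$ is almost surely finite. By equivariance, $g^{-1}N(g)$ has the same law as $N(1)$. Given $\eta>0$, choose a finite set $B\ni1$ with $\mu(N(1)\not\subset B)<\eta$. Apply $n$-recurrence to $\lambda$ and
\[
F=\{1,\lambda^{-1}\}\,B\,\{1,\lambda\}
\]
to obtain $\epsilon_j$ and $d_j$ as in \eqref{E: recurrent}. Set $d_n=1$, and define
\[
g_0=1,\qquad g_j=g_{j-1}\lambda^{\epsilon_j}d_j,\qquad
h_j=\begin{cases}g_{j-1},&\epsilon_j=1,\\ g_{j-1}\lambda^{-1},&\epsilon_j=-1,\end{cases}
\qquad\text{for }1\le j\le n.
\]
These elements are not random. We have $g_n\in H$, and the edge $e_{h_j}$ joins $[g_{j-1}]$ to $[g_{j-1}\lambda^{\epsilon_j}]$. For $j<n$, the element $h_j^{-1}h_{j+1}$ lies in $\{1,\lambda\}\,d_j\,\{1,\lambda^{-1}\}$. Since $d_j\notin F$, it does not lie in $B$. Hence
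\begin{equation}\label{E: angle}
h_j\ne h_{j+1}\qquad\text{and}\qquad\mu\big(h_{j+1}\in N(h_j)\big)<\eta.
\end{equation}

Let $A$ be the event that $g_0,\dots,g_{n-1}\in U$. Then $\mu(A)\ge p^n$. On $A$, each of the cosets $g_0H,\dots,g_nH=g_0H$ lies in a single class. So $[g_{j-1}\lambda^{\epsilon_j}]=[g_j]$ and $[g_n]=[g_0]$, and $e_{h_1},\dots,e_{h_n}$ is a closed path in $\Y$.

Choose $i<j$ with $[g_i]=[g_j]$ and $j-i$ minimal. If $j=i+1$, then $e_{h_j}$ is a loop. Otherwise $e_{h_{i+1}},\dots,e_{h_j}$ is a cycle, where for $j=i+2$ we use that $h_{i+1}\ne h_{i+2}$. In this case $h_{i+2}\in N(h_{i+1})$. Each edge is a loop with probability $\tau_t(\lambda)$, so \eqref{E: angle} gives
\[
p^n\le\mu(A)\le n\,\tau_t(\lambda)+n\eta.
\]
As $\eta$ was arbitrary, \eqref{E: lower} follows.

The action $\Lambda\on X_{\Lambda_0}$ is ergodic because $[\Lambda:\Lambda_0]=\infty$. By Lemma \ref{L: twopoint} together with \eqref{E: cheap} and \eqref{E: lower}, its cost is at most $1+(K+1)p$. Now let $p\to0$.
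\end{proof}

\section{The Gaussian Deformation and Limits of $\Gamma$}\label{S: deform}

An identity of $\Gamma$ makes $\Gamma$ recurrent in each of its limits. To apply Theorem \ref{T: deduce}, we need a limit whose coset action can be approximated by actions of $\Gamma$.

\subsection{A limit from an unbounded cocycle}
Let $b:\Gamma\to\mathcal H$ be a 1-cocycle for an orthogonal representation $\pi$. We recall the deformation of \cite[Section 4]{Ho16} in the case of a group, where it is due to \cite{PS12, Si11}. The Gaussian action $\sigma:\Gamma\on\Omega$ of $\pi$ carries unitaries $w(v)\in L^\infty(\Omega)$, $v\in\mathcal H$, with
\[
w(v+v')=w(v)w(v'),\qquad\sigma_g(w(v))=w(\pi(g)v),\qquad\int w(v)=e^{-\|v\|^2}.
\]
So $c_t(g)=w(tb(g))$ is a multiplicative cocycle for each $t$. The deformation is the family of automorphisms of $L^\infty(\Omega)\rtimes\Gamma$ which fix $L^\infty(\Omega)$ and send $u_g$ to $c_t(g)u_g$. Its coefficients
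\begin{equation}\label{E: coefficient}
\psi_t(g)=\int c_t(g)=e^{-t^2\|b(g)\|^2}
\end{equation}
are positive definite, since $\psi_t(g^{-1}h)=\langle c_t(h),c_t(g)\rangle$. They tend to 1 pointwise as $t\to0$. If $b$ is unbounded the convergence is not uniform, and we exploit this as follows.

\begin{prop}\label{P: deform}
Suppose that $\Gamma$ has an unbounded 1-cocycle $b$ into an orthogonal representation. Then there are a limit $\Lambda$ of $\Gamma$, a subgroup $\Gamma\le\Lambda_0\le\Lambda$ of infinite index in $\Lambda$, and numbers $t_k\to0$ such that
\[
\psi_{t_k}(\rho_k(\lambda))\to1_{\Lambda_0}(\lambda)\qquad\text{for all }\lambda\in\Lambda.
\]
\end{prop}
\begin{proof}
Since $b$ is unbounded, we can choose $h^j_k\in\Gamma$, for $j,k\ge1$, with $\|b(h^i_k)-b(h^j_k)\|\ge k$ whenever $i\neq j$. Let $\Lambda$ and $h^j$ be given by Lemma \ref{L: limits}. Passing to a further subsequence, we may assume that for each $\lambda\in\Lambda$ the sequence $\|b(\rho_k(\lambda))\|$ is either bounded or tends to infinity. Let $\Lambda_0$ be the set of $\lambda$ for which it is bounded.

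We have $\|b(g^{-1}h)\|=\|b(h)-b(g)\|$ for $g,h\in\Gamma$. It follows that $\Lambda_0$ is a subgroup containing $\Gamma$, and that the cosets $h^j\Lambda_0$ are distinct. As $\Lambda$ is countable, we can choose $t_k\to0$ so slowly that $t_k\|b(\rho_k(\lambda))\|\to\infty$ for every $\lambda\notin\Lambda_0$. The conclusion now follows from \eqref{E: coefficient}.
\end{proof}

\subsection{Transferring cost from the limit}

\begin{prop}\label{P: transfer}
Let $\Gamma$ be infinite and finitely generated, let $\Lambda$ be a limit of $\Gamma$, and let $\Lambda_0\le\Lambda$. Let $\varphi_k:\Gamma\to\RR$ be positive definite, with $\varphi_k(1)=1$ and $\varphi_k(\rho_k(\lambda))\to1_{\Lambda_0}(\lambda)$ for all $\lambda\in\Lambda$. Then
\[
\limsup_{k\to\infty}\,\cost(\Gamma\on X_{\varphi_k})\le\cost(\Lambda\on X_{\Lambda_0}).
\]
\end{prop}
\begin{proof}
For finite $L\subset\Lambda$, call a subset of $(\RR\times[0,1])^L$ \emph{elementary} if it is a finite union of products of intervals. Such sets form an algebra. We also regard them as subsets of $X_{\Lambda_0}$, where their boundaries are null because every real coordinate has an atomless law.

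Let $x\in X_{\Lambda_0}$ and $x^k\in X_{\varphi_k}$ be random. For large $k$, the map $\rho_k$ is injective on $L$, and the covariance of the Gaussian coordinates of $x^k$ at $\rho_k(g)$ and $\rho_k(h)$ is $\varphi_k(\rho_k(g^{-1}h))$ for $g,h\in L$. So $(x^k_{\rho_k(g)})_{g\in L}$ converges in law to $(x_g)_{g\in L}$. In particular,
\begin{equation}\label{E: converge}
\mathbb P\big[(x^k_{\rho_k(g)})_{g\in L}\in E\big]\to\mathbb P\big[(x_g)_{g\in L}\in E\big]\qquad\text{for every elementary }E.
\end{equation}

Let $S$ be a finite generating set of $\Gamma$, and let $\epsilon>0$. Let $\G=(E_\lambda)$ be an a.e. connected graphing of $\Lambda\on X_{\Lambda_0}$ with $C(\G)<c$. There is a finite set $B\subset\Lambda$ containing $S\cup\{1\}$ such that, for each $s\in S$, with probability greater than $1-\epsilon$ the graph $\G(x)$ contains a path from $1$ to $s$ inside $B$. Such paths use only the sets $E_\lambda$ with $\lambda\in B^{-1}B$. Discard the other sets, and replace these by elementary sets $E'_\lambda\subset(\RR\times[0,1])^L$, for one finite $L$. If the approximation is close enough, the resulting graphing $\G'$ has $C(\G')<c$ and still has the stated property.

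Define a graphing $\G_k$ of $\Gamma\on X_{\varphi_k}$ by joining $\gamma$ to $\gamma\rho_k(\lambda)$, for $\lambda\in B^{-1}B$, whenever
\[
(x^k_{\gamma\rho_k(l)})_{l\in L}\in E'_\lambda.
\]
By \eqref{E: converge}, $C(\G_k)<c$ for large $k$.

The existence of a path from $1$ to $s$ inside $B$ in $\G'(x)$ is an elementary condition $E_s^*$ on $(x_g)_{g\in BL}$. For large $k$, we have $\rho_k(gh)=\rho_k(g)\rho_k(h)$ for all $g\in B$ and $h\in L\cup B^{-1}B$. So if $(x^k_{\rho_k(g)})_{g\in BL}\in E_s^*$, then $\rho_k$ carries the corresponding path to a path in $\G_k(x^k)$ from $\rho_k(1)=1$ to $\rho_k(s)=s$. By \eqref{E: converge}, this happens with probability greater than $1-\epsilon$ for large $k$.

Finally, add the edge from $\gamma$ to $\gamma s$, for $s\in S$, whenever these two vertices are not connected in $\G_k(x^k)$. The result is a connected graphing of cost less than $c+|S|\epsilon$.
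\end{proof}

\section{Groups with an Identity}\label{S: main}

Theorems \ref{T: law} and \ref{T: mixed} will both follow from the next result.

\begin{theorem}\label{T: word}
Let $\Gamma$ be a countably infinite group. If some word $u$ which is regular over $\Gamma$ takes only finitely many values on $\Gamma$, then $\cost(\Gamma)=1$.
\end{theorem}
\begin{proof}
First suppose that $\Gamma$ is finitely generated. If $\Gamma$ has property (T), we are done by (C3). If not, then by the Delorme--Guichardet theorem \cite[Theorem 2.12.4]{BHV08} it has an unbounded 1-cocycle into an orthogonal representation. Take $\Lambda$, $\Lambda_0$ and $t_k$ from Proposition \ref{P: deform}.

By Lemma \ref{L: limits}, $u(\Lambda^r)\subset\Gamma$. So by Lemma \ref{L: words}, $\Gamma$ is $n$-recurrent in $\Lambda$, where $n$ is the length of $u$. Theorem \ref{T: deduce}, applied with $H=\Gamma$, gives $\cost(\Lambda\on X_{\Lambda_0})=1$. Proposition \ref{P: transfer}, applied with $\varphi_k=\psi_{t_k}$, then shows that the costs of the free actions $\Gamma\on X_{\varphi_k}$ tend to 1. Thus $\cost(\Gamma)=1$.

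In general, write $\Gamma$ as an increasing union of finitely generated subgroups $\Gamma_k$ containing the constants of $u$. If all $\Gamma_k$ are finite, then $\Gamma$ is amenable and (C1) applies. So we may assume that they are all infinite. If $u$ is regular over some $\Gamma_k$, then it is regular over all later ones, and we conclude by the first case and Lemma \ref{L: union}.

Otherwise, some critical constant $c$ has finite conjugacy class in every $\Gamma_k$. The normal closure of $c$ in $\Gamma_k$ then lies in the FC-center of $\Gamma_k$, which is amenable. The union of these normal closures is an amenable normal subgroup of $\Gamma$. It is infinite because $u$ is regular over $\Gamma$. So (C1) applies again.
\end{proof}

\begin{repA}
Every countably infinite group which satisfies a law has cost $1$ and vanishing first $\ell^2$-Betti number. In particular, this holds for every countably infinite group of bounded exponent.
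\end{repA}
\begin{proof}
A law is a regular word whose only value is the identity. Apply Theorem \ref{T: word} and \eqref{E: betti}.
\end{proof}

\begin{repB}
Let $\Gamma$ be a countable group with $\cost(\Gamma)>1$, for instance one with $\bone(\Gamma)>0$. Then the FC-center $W$ of $\Gamma$ is finite, and $\Gamma/W$ has no mixed identity.
\end{repB}
\begin{proof}
The group $\Gamma$ is infinite, since finite groups have cost less than 1. The subgroup $W$ is amenable and normal, so it is finite by (C1).

Suppose that $\Gamma/W$ has a mixed identity. A nontrivial constant is not an identity, so the mixed identity is given by a word of positive length whose critical constants are nontrivial. Lift the constants to obtain a word $u$ over $\Gamma$. Its critical constants lie outside $W$, so $u$ is regular over $\Gamma$. All values of $u$ lie in the finite set $W$. By Theorem \ref{T: word}, $\cost(\Gamma)=1$, a contradiction.
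\end{proof}

\section{Fixed Price}\label{S: price}

We now replace the coefficients of the deformation by finitely supported positive definite functions coming from abelian subgroups.

\begin{repC}
Let $\Gamma$ be a finitely generated group which satisfies a law and has abelian subgroups of arbitrarily large or infinite order. Then $\Gamma$ has fixed price $1$.
\end{repC}
\begin{proof}
Choose abelian subgroups $A_k\le\Gamma$ with $|A_k|\ge k$, and elements $h^j_k\in A_k$, $j\ge1$, with $h^1_k,\dots,h^k_k$ distinct. Let $\Lambda$ be the limit given by Lemma \ref{L: limits}. Passing to a further subsequence, we may assume that each $\lambda\in\Lambda$ has $\rho_k(\lambda)\in A_k$ either for all large $k$ or for only finitely many $k$. The elements of the first kind form an abelian subgroup $\Lambda_0$. It is infinite because it contains the distinct elements $h^j$.

If $[\Lambda:\Lambda_0]<\infty$, then $\Gamma$ is virtually abelian and (C1) applies. So assume that the index is infinite. By Lemma \ref{L: limits}, $\Lambda$ satisfies the same law as $\Gamma$. By Lemma \ref{L: words}, $\Lambda_0$ is $n$-recurrent in $\Lambda$ for some $n$. Theorem \ref{T: deduce}, applied with $H=\Lambda_0$, gives $\cost(\Lambda\on X_{\Lambda_0})=1$.

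Since $A_k$ is amenable and $\Lambda_0$ is countable, there are nonempty finite sets $F_k\subset A_k$ such that the functions
\[
\varphi_k(g)=|gF_k\cap F_k|/|F_k|,\qquad g\in\Gamma,
\]
satisfy $\varphi_k(\rho_k(\lambda))\to1$ for every $\lambda\in\Lambda_0$. For $\lambda\notin\Lambda_0$ we have $\varphi_k(\rho_k(\lambda))=0$ for large $k$, because $\varphi_k$ is supported in $A_k$.

Let $(\zeta_g)_{g\in\Gamma}$ be independent standard Gaussians. The field $\xi_g=|F_k|^{-1/2}\sum_{a\in F_k}\zeta_{ga}$ has covariance $\varphi_k(g^{-1}h)$. So $\varphi_k$ is positive definite, and $\Gamma\on X_{\varphi_k}$ is a free factor of the Bernoulli action with base $\RR\times[0,1]$. By Proposition \ref{P: transfer}, this Bernoulli action has cost 1. By (C4), so does every free pmp action.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C: price}]
For (1), a group of unbounded exponent has cyclic subgroups of arbitrarily large or infinite order. An infinite 2-group has an infinite abelian subgroup by \cite{He66}. An infinite, finitely generated, residually finite group has unbounded exponent, by Zelmanov's solution of the restricted Burnside problem \cite{Ze90}. In each case Theorem \ref{T: price} applies.

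For (2), Ab\'ert and Nikolov \cite[Theorem 1]{AN12} proved that
\[
\lim_{k\to\infty}\frac{\operatorname{rank}(\Gamma_k)-1}{[\Gamma:\Gamma_k]}=\cost\big(\Gamma\on\varprojlim\Gamma/\Gamma_k\big)-1.
\]
The right side vanishes by (1).
\end{proof}

\section{Application to Measure Equivalence}\label{S: ME}

Recall that two groups are \emph{measure equivalent} if they have commuting free measure preserving actions on a nonzero $\sigma$-finite measure space, each with a fundamental domain of finite measure. Theorem \ref{T: mixed} yields an algebraic condition satisfied by every group in certain measure equivalence classes.

\begin{repE}
Let $\Gamma$ be a countable group which is measure equivalent to a free product of two infinite groups, or which is nonamenable and has a free pmp action with treeable orbit equivalence relation. Then $\Gamma$ satisfies no law, and its quotient by the FC-center has no mixed identity.
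\end{repE}
\begin{proof}
A free product of two infinite groups has $\bone\ge1$, and measure equivalent groups have proportional $\ell^2$-Betti numbers \cite{Ga02}. So in the first case $\cost(\Gamma)>1$ by \eqref{E: betti}. In the second case $\cost(\Gamma)>1$ as well, because a nonamenable group of cost 1 has no treeable free action \cite[Th\'eor\`eme 4]{Ga00}. Now apply Theorems \ref{T: law} and \ref{T: mixed}.
\end{proof}

\end{document}
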